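# Arnold diffusion for typical real-analytic perturbations, in any number of degrees of freedom

Claude

*Autonomous unpublished manuscript*

## 1. Results

We study
$$H=h(p)+\varepsilon f(\theta,p,t),\qquad \theta\in\mathbb T^n,\ p\in\mathbb R^n,\ t\in\mathbb T=\mathbb R/\mathbb Z,\quad n\ge2 .$$
Throughout, $h$ is $C^2$ and *convex*, meaning $C_0^{-1}\le\partial^2h\le C_0$ for some $C_0$. Arnold [A] gave an analytic example in which the actions drift by an amount independent of $\varepsilon$, and asked whether this is typical. Kaloshin and Zhang [KZ1] introduced dominant Hamiltonians as a step toward the finitely smooth form of this question. We treat the analytic form.

Fix $\sigma>0$. Let $\mathcal X^\omega$ be the space of real functions $f$ that extend continuously to the strip where all variables have imaginary part at most $\sigma$ in modulus, are holomorphic inside it, and converge uniformly to a function of $(\theta,t)$ as $|p|\to\infty$. It carries the sup norm. For $2\le r\le\infty$, let $\mathcal X^r$ be the space of $C^r$ functions $V(\theta,t)+f_0$, where $f_0$ and its derivatives up to order $r$ vanish at infinity. The conditions at infinity make these spaces separable. Let $\mathcal X$ be any one of them.

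A property is **cusp-generic at $h$** if there are open sets $\mathcal V_\varepsilon\subset\mathcal X$, increasing as $\varepsilon\downarrow0$ and with dense union, such that for each $\varepsilon$ the Hamiltonian $h+\varepsilon f$ has the property for an open dense set of $f\in\mathcal V_\varepsilon$. This is Mather's notion, used in [KZ1], with density required for each $\varepsilon$ separately.

Call $h$ **globally unstable** if, for all nonempty open sets $B_1,\dots,B_m\subset\mathbb R^n$, it is cusp-generic at $h$ that some orbit has $p(t)$ visiting $B_1,\dots,B_m$ in this order.

**Theorem 1.** *Let $n\ge2$, and let $\mathcal X$ be $\mathcal X^\omega$ or $\mathcal X^r$ with $2\le r\le\infty$.*

*(a) Every positive definite quadratic form with rational coefficients, in particular $h=\frac12|p|^2$, is globally unstable.*

*(b) For every convex $h$, the function $h+\psi$ is globally unstable for a residual set of small $\psi=\psi(p)\in\mathcal X$.*

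*(c) For every convex $h$ and every $R>0$, the existence of an orbit with $|p(t_2)-p(t_1)|>R$ is cusp-generic at $h$.*

For the standard kinetic energy and for generic convex $h$, this proves the conjecture on $\gamma$-dense orbits in [KZ1, Appendix A] with $r_0=2$, together with its real-analytic version.

**Previous results.** Mather [M] announced cusp-generic diffusion for $n=2$. Proofs for $2\frac12$ and $3$ degrees of freedom are due to Kaloshin–Zhang [KZ2] and Cheng [C], with related work by Marco and Gidea–Marco. In arbitrary dimension, Bernard–Kaloshin–Zhang [BKZ] proved drift along a resonant segment, and Cheng–Xue [CX] proved global diffusion. These results are in smooth categories and use compactly supported perturbations.

Analytic genericity is known for a priori chaotic systems [GT] and in some a priori unstable settings, such as [CL]. There the hyperbolicity is given in advance. As far as I know, no genericity theorem was known for analytic perturbations of a convex $h(p)$, even for $n=2$ and even in the form (c).

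**What is not proved.** I do not obtain global instability for every convex $h$, because of condition (O) in §5. In (c), the region of drift depends on $f$. There is no claim about diffusion times or about a full neighbourhood of $h$.

**Method.** There are two new ingredients.

1. Theorem 2 replaces bump functions by high powers of trigonometric polynomials. These disturb the Aubry set. However, when its time section is one-dimensional, connections can be approximated in polynomial time, and over that time the disturbance is negligible.
2. An explicitly solvable model (§4) lets us cross strong resonances and change direction while avoiding the singular analysis at the critical energy.

The idea of letting the path depend on the perturbation comes from [KZ1]. The counting in §3 is related to the dimension argument of Cheng–Yan [CY] and to the isolation lemma of Mulmuley–Vazirani–Vazirani. Lemma 3 is in the spirit of the work of Mather and Fathi–Figalli–Rifford on quotient Aubry sets.

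## 2. Quoted tools

Put $M=\mathbb T^n\times\mathbb T$, with points $z=(\theta,t)$, and write $k=(\bar k,k_0)\in\mathbb Z^{n+1}$. Hamiltonians are $C^2$, with bounded second derivatives and uniformly positive $\partial_{pp}^2H$. Orbits are taken in the extended phase space.

Let $L$ be the Lagrangian and $\alpha$ Mather's function. The *$c$-action* of a curve is $\int(L-c\cdot\dot\theta+\alpha(c))\,dt$. A *weak KAM solution* is a Lipschitz function $u$ on $M$ whose increment along any curve is at most the $c$-action, with equality along some backward-infinite curve ending at any given point. Curves giving equality are *calibrated*.

**(F1) Aubry–Mather theory** (Mather, Mañé, Fathi; see [B1, B2]).

- The Aubry set $\mathcal A(c)$ is nonempty, compact and invariant. Its orbits are calibrated by every weak KAM solution. Its invariant probability measures minimize $\int L$ among closed measures with the same rotation vector.
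- $\mathcal A(c)$ is partitioned into static classes. Each is compact, invariant and chain transitive, with pseudo-orbits inside the class.
- The Mañé set $\mathcal N(c)$ consists of the orbits calibrated on $\mathbb R$ by some solution. Each orbit of $\mathcal N\setminus\mathcal A$ is heteroclinic between two different static classes. All those issuing from one class are calibrated by a common solution.
- If the number of static classes is finite and at least two, then $\mathcal N\ne\mathcal A$.
- The Aubry set on a finite cover is the preimage of the Aubry set.

**(F2) Graph property.** Suppose the orbit through $(\theta,p,t)$ is calibrated by $u$ on $\mathbb R$. Adding a linear drift to the preceding and following unit segments gives
$$|u(\theta+\xi,t)-u(\theta,t)-(p-c)\cdot\xi|\le C|\xi|^2. \tag{1}$$
The upper bound needs only backward calibration. The constant depends only on a bound for the second derivatives of $L$ in $(\theta,\dot\theta)$. Consequently, on such orbits $p$ is a Lipschitz function of $\theta$ at fixed $t$, with constant depending only on $C$. In particular, these orbits have disjoint projections to $M$, and we identify them with their projections.

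**(F3) Bernard's forcing relation** [B1]. A pseudograph of class $c$ is the graph of $c+du$, with $u$ semiconcave on $\mathbb T^n$. Let $\phi$ be the time-one map. The class $c$ *forces* $c'$ if there is $l$ such that, for every pseudograph $\mathcal G$ of class $c$, the set $\bigcup_{i=1}^l\phi^i(\mathcal G)$ contains the closure of a pseudograph of class $c'$. Mutual forcing is an equivalence relation.

- [B1, Proposition 0.10] If $c_1,\dots,c_m$ are equivalent, some orbit visits in turn any prescribed neighbourhoods of their Aubry sets.
- [B1, Theorem 0.12] If $\mathcal A(c)$ has finitely many static classes, and $\mathcal N(c)\setminus\mathcal A(c)$ is nonempty and consists of finitely many orbits, then $c$ is interior to its equivalence class.

**Covers.** We use only the covers
$$\widetilde M=\mathbb R^{n+1}/\{z\in\mathbb Z^{n+1}:\kappa\cdot z\equiv0 \bmod \nu\}, \tag{2}$$
where $\kappa\in\mathbb Z^{n+1}$ and $\nu$ is a prime not dividing $\bar\kappa$. The lattice contains a vector $(m_0,1)$. The substitution $\theta\mapsto\theta-m_0t$ preserves the time-one map and turns (2) into a cover of the configuration torus. So (F1)–(F3) apply on $\widetilde M$.

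Forcing on the cover implies forcing on the base. Indeed, given the semiconcave function obtained upstairs, take the minimum of its deck translates. The pseudograph of this minimum lies in the projection of the original pseudograph.

## 3. A genericity theorem for analytic potentials

Put $w_k=e^{2\pi(\sigma+1)|k|_1}$, and consider the random potential
$$V=\xi_0+\sqrt2\sum_k w_k^{-1}\big(\xi_k\cos 2\pi k\cdot z+\xi'_k\sin2\pi k\cdot z\big).$$
The sum contains one vector from each pair $\pm k\neq0$, and the coefficients are independent standard Gaussians. Almost surely $V\in\mathcal X^\omega$, and every ball around $0$ has positive probability.

The norm $\|g\|_*=\sum w_k|\hat g_k|$ is submultiplicative and dominates the Euclidean norm associated with this Gaussian. Orthogonal projection and Hadamard's inequality therefore give:

**(G)** If $g_1,\dots,g_l$ are linearly independent real trigonometric polynomials with $\|g_i\|_*\le1$, then $V=V'+\sum a_ig_i$, where $a\in\mathbb R^l$ is independent of $V'$ and has density at most $1$.

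For $k\ne0$, $b\in\mathbb Q$ and $z'\in M$, set
$$Q(z)=\sin^2\pi(k\cdot z-b),\qquad \Pi_{z'}(z)=\prod_{i=1}^{n+1}\cos^2\pi(z_i-z'_i).$$
The number $C_k=\|Q\|_*\|\Pi_{z'}\|_*\ge1$ does not depend on $b$ or $z'$. Put $\rho(k)=(2C_k)^{-5}$. This threshold does not depend on the Hamiltonian.

**Definition.** A class $c$ is **thin** for $H$ if, for some cover (2) and some $k,b$, the Aubry set over $\widetilde M$ is a disjoint union of finitely many, and at least two, nonempty compact invariant *pieces* such that:

- **(T1)** $Q<\rho(k)$ on all pieces, and no component of $\{Q<1\}\subset\widetilde M$ meets two pieces.
- **(T2)** Each piece projects injectively to $M$. Either it contains exactly one minimal invariant set, or all its minimal invariant sets are periodic orbits with a common rotation vector.
- **(T3)** For each orbit $\gamma$ of the Mañé set over $\widetilde M$, the set $(\mathcal A\cup\gamma)\cap\{t=0\}$ can be covered by $O(1/d)$ sets of diameter at most $d$, as $d\to0$. The constant may depend on $\gamma$.

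**Theorem 2.** *Fix $H$. For almost every $V$, every class that is thin for $H+V$ is interior to its forcing class for $H+V$.*

One null set serves for all classes simultaneously. We begin with a deterministic lemma.

**Lemma 3.** *Let $c$ be thin. On $\widetilde M$, let $\gamma$ be calibrated by $u$ and heteroclinic from a static class $S_-$ to a static class $S_+$. Fix $z_\pm\in S_\pm\cap\{t=0\}$ and a sufficiently large integer $T_0$. For all small $d$ there is a curve from $z_-$ to $z_+$ that*

- *contains $\gamma|_{[-T_0,T_0]}$ and otherwise lies in $\{Q<\rho(k)\}$;*
- *has duration and length $O(1/d)$;*
- *has $c$-action at most $u(z_+)-u(z_-)+O(d)$.*

*Proof.* Take $T_0$ so large that the closures of both tails of $\gamma$ lie in $\{Q<\rho(k)\}$. Let $Y$ be the section $\{t=0\}$ of $S_+\cup\gamma([T_0,\infty))$, and let $\varphi$ be the time-one map on $Y$. By chain transitivity there is a $d$-pseudo-orbit $x_0=\gamma(T_0),\dots,x_l=z_+$ in $Y$.

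Partition $Y$ into $O(1/d)$ cells of diameter at most $d$. Shorten the pseudo-orbit by going from $x_i$ directly to the last point of the sequence lying in the cell of $x_{i+1}$. Each cell is then entered at most once. We obtain a $2d$-pseudo-orbit with the same endpoints and $O(1/d)$ steps.

Realize a step from $x$ to $x'=\varphi(x)+\xi$ by adding the drift $t\xi$ to the unit orbit segment starting at $x$. The segment stays in $\{Q<\rho(k)\}$ for small $d$. By the first variation formula and (1), its action is $u(x')-u(x)+O(d^2)$. The total error is $O(d)$.

The same construction joins $z_-$ to $\gamma(-T_0)$, using a pseudo-orbit stopped at its first arrival there. ∎

### Proof of Theorem 2

**Step 1: almost surely, the pieces are the static classes.** We use Mañé's convexity argument. Fix a rational rotation vector. The minimum of $\int(L-V)$ over closed measures with this rotation vector is concave in each Gaussian coefficient. By Fubini it is almost surely differentiable in each of them. All minimizers then have the same Fourier coefficients, and hence the same projection to $M$. Almost surely this holds for all rational rotation vectors.

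By (F1) and (F2), no Aubry set over $M$ then contains two periodic orbits with the same rotation vector. By (T2), each piece of a thin class contains exactly one minimal set. A static class lies in one piece, being chain transitive, and it contains a minimal set. So the pieces are exactly the static classes.

By (F3) and the remark on covers, it remains to exclude infinitely many orbits of the Mañé set between two pieces.

**Step 2: a family of unlikely events.** Put $n_*=13n+15$. Fix a cover, $k$, $b$, rational points $z'_1,\dots,z'_{n_*}\in M$, and a rational $\tau\in(1/(2C_k),1/C_k)$. There are countably many such choices. For $m\ge1$ define
$$\phi_i=Q\,\Pi_{z'_i}/C_k,\qquad g_i=\phi_i^m,\qquad\delta=\tau^m.$$
Then $g_i\ge0$, $\|g_i\|_*\le1$, and
$$g_i\le\delta^5\quad\text{on }\{Q<\rho(k)\}. \tag{3}$$

Partition the section $\{t=0\}$ of $\widetilde M$ into $O(\delta^{-3n})$ cells of diameter at most $\delta^3$. A *label* consists of two cells $D_-,D_+$ and a point $(c',\alpha',y)\in\delta^6\mathbb Z^{n+2}$ of norm at most $1/\delta$. There are $O(\delta^{-13n-14})$ labels.

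Given a label, let $\mathcal C_i$ be the set of curves from $D_-$ to $D_+$, of duration and length at most $\delta^{-3}$, along which
$$\int g_i\,dt\ge\delta,\qquad\sum_{j\ne i}\int g_j\,dt\le\delta/2. \tag{4}$$
These sets do not depend on $V$. Put
$$F_i(V)=\inf_{\mathcal C_i}\int(L-V-c'\cdot\dot\theta+\alpha')\,dt .$$
Let $\Omega_m$ be the event that, for some label, $|F_i(V)-y|\le\delta^2$ for all $i\le n_*$. We claim that
$$\mathbb P(\Omega_m)=O(\delta). \tag{5}$$

Fix a label for which all $\mathcal C_i$ are nonempty. By the diagonal dominance in (4), the $g_i$ are linearly independent. Apply (G) and condition on $V'$. Given $a,a'$, choose $i$ with $|a_i-a_i'|=\|a-a'\|_\infty$. By (4), passing from $a$ to $a'$ changes the actions of all curves in $\mathcal C_i$ in the same direction, and by at least $\frac\delta2\|a-a'\|_\infty$. Hence
$$|F_i(a)-F_i(a')|\ge\tfrac\delta2\|a-a'\|_\infty .$$
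The set of $a$ satisfying all the inequalities for this label therefore has sup-norm diameter at most $4\delta$. Its probability is at most $(4\delta)^{n_*}$. Summing over labels proves (5).

Thus, almost surely, there is no choice of the fixed data for which $V\in\Omega_m$ for all large $m$.

**Step 3: infinitely many connections produce such a choice.** Suppose $c$ is thin for $H+V$, and infinitely many orbits $\gamma_i$ of the Mañé set go from a piece $S_-$ to another piece $S_+$. They are calibrated by one solution $u$, so they are disjoint in $\widetilde M$. By (T1), the projection of $\gamma_i$ to $M$ contains a point $z_i$ with $Q(z_i)=1$.

Each $z_j$ lies on at most $\nu$ of the projected orbits. An infinite directed graph of bounded out-degree has arbitrarily large independent sets. We may therefore select $n_*$ orbits such that $z_j$ is not on the projection of $\gamma_i$ for $i\ne j$. It is not in the closure of that projection either, since $Q<1$ on $S_\pm$.

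The function $Q\Pi_{z_j}$ equals $1$ only at $z_j$. Choosing rational $z_j'$ close to $z_j$, we find an admissible $\tau$ with
$$\sup_{\gamma_i}\phi_j<\tau<\sup_{\gamma_i}\phi_i\qquad(i\ne j). \tag{6}$$

Apply Lemma 3 to each $\gamma_i$, with common endpoints $z_\pm$, a fixed large $T_0$, and $d=\delta^{5/2}$. Along $\gamma_i|_{[-T_0,T_0]}$, (6) gives $\delta^{-1}\int g_i\to\infty$ and $\delta^{-1}\int g_j\to0$ for $j\neq i$, as $m\to\infty$. By (3), the rest of the curve contributes $O(\delta^{5/2})$ to each integral. So the $i$-th curve satisfies (4) for large $m$.

Take a label with $z_\pm\in D_\pm$ and with $(c',\alpha',y)$ within $O(\delta^6)$ of $(c,\alpha(c),u(z_+)-u(z_-))$. The curves just constructed give $F_i\le y+O(\delta^{5/2})$. The inequality defining weak KAM solutions, applied to every curve of $\mathcal C_i$, gives $F_i\ge y-O(\delta^3)$. Hence $V\in\Omega_m$ for all large $m$. By Step 2 this has probability zero. ∎

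## 4. A solvable model at a full resonance

Equip $\mathbb R^n$ with a scalar product $\langle\cdot,\cdot\rangle$. Let $N=\mathbb R^n/\mathcal L$, where $\mathcal L\subset\mathbb Q^n$ is a full lattice. Let $\mathcal E$ be a finite nonempty set of unit vectors with rational directions. For $e\in\mathcal E$, let $\ell_e\subset N$ be the closed line through $0$ in direction $e$.

Let $U_0$ be a trigonometric polynomial on $N$ with minimum $0$. Assume that either

- $U_0=0$; or
- $\mathcal E=\{e,-e\}$ and $U_0(q)$ depends only on $\langle e,q\rangle$.

Choose a rational point outside the lines, which is possible since $n\ge2$. In the second case, slide it in direction $e$ to a zero of $U_0$. Call the resulting point $O$. Then $U_0(O)=0$, and each character $N\to\mathbb T$ that vanishes on a line $\ell_e$ takes a rational value at $O$.

Summing $\sin^2\pi(\cdot)$ over a basis of the characters vanishing on a line $\ell$ gives a trigonometric polynomial $G_\ell\ge0$. It vanishes exactly on $\ell$ and has positive normal Hessian there. Let $G$ be the product of the $G_\ell$ over the distinct lines, normalized by $G(O)=1$. Similarly, let $D\ge0$ be a trigonometric polynomial vanishing only at $O$, with positive Hessian there. Put
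$$U=U_0+W,\qquad W=\mu\,GD-\mu^3G(2-G), \tag{7}$$
and consider the Lagrangian $\frac12|\dot q|^2+U(q)$.

**Lemma 4.** *For all small $\mu>0$ the following holds. For each $e\in\mathcal E$ and $\lambda\ge0$ there are $E\in\mathbb R$ and $v\in C^1(N)$ such that, with $X=\lambda e+\nabla v$,*
$$\mathcal R:=E+U-\tfrac12|X|^2\ge0 .$$
*The complete curves satisfying $\dot q=X(q)$ and $\mathcal R(q)=0$ form a set $Z\subset TN$ consisting of the equilibrium $O$, or one periodic orbit along $\ell_e$, or both.*

*The equilibrium is hyperbolic. Along the periodic orbit, the linearized equation splits into a tangential part with at most linear growth and a hyperbolic normal part.*

*Proof.* Put $E_0=\mu^3$. Since
$$W+E_0=\mu GD+\mu^3(1-G)^2,$$
both $W+E_0$ and $U+E_0$ are nonnegative and vanish only at $O$, nondegenerately. Thus $O$ is a hyperbolic equilibrium.

Fix concentric embedded balls $B\Subset B'$ around $O$, with closures disjoint from the lines. Let $\chi$ be a cutoff supported in $B'$ and equal to $1$ on $B$. For small $\mu$ we have $W\ge\frac\mu2GD$ outside $B$.

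Write $x=\langle e,q\rangle$ and $a_E(x)=\sqrt{2(E+U_0(x))}$. For $E\ge E_0$ define
$$\beta_E=\int_{x(O)}^x(a_E-a_{E-E_0})\,dx\quad\text{on }B',\qquad X_E=a_Ee-\nabla(\chi\beta_E).$$
Then $X_E=\bar a_Ee+\nabla v$ with $v\in C^1(N)$, where $\bar a_E$ is the mean of $a_E$. There are three regions.

- Outside $B'$, we have $\mathcal R=W$.
- In $B$, we have $\mathcal R=W+E_0$.
- In $B'\setminus B$, use $0\le a_E-a_{E-E_0}\le2E_0/\sqrt{2E}$ and $a_E\le C\sqrt{1+E}$. These give $\mathcal R=W+O(\sqrt{E_0})$, uniformly in $E\ge E_0$. This is positive, since there $W\ge\mathrm{const}\cdot\mu$, whereas $\sqrt{E_0}=\mu^{3/2}$.

So $\mathcal R\ge0$, and it vanishes exactly on the lines and at $O$. On the lines $X_E=a_Ee\neq0$, so the only complete integral curve contained in them is $\ell_e$. It is an orbit because $\nabla W=0$ on it. Also $X_E(O)=\sqrt{2(E-E_0)}\,e$, which vanishes exactly when $E=E_0$. This covers all $\lambda\ge\lambda_0:=\bar a_{E_0}$.

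For $\lambda<\lambda_0$, take $E=E_0$ and $X=(\lambda/\lambda_0)X_{E_0}$. Then $\mathcal R\ge(1-\lambda^2/\lambda_0^2)(E_0+U)$, and $Z$ is the equilibrium.

On $\ell_e$, the Hessian of $W$ annihilates $e$, and that of $U_0$ annihilates $e^\perp$. So the linearized equation splits. The tangential equation $\ddot\xi=U_0''\xi$ has the nonzero periodic solution $\dot x$. Its monodromy is therefore unipotent, and its solutions grow at most linearly.

The normal equation is $\ddot\xi=\partial^2W\,\xi$ on $e^\perp$. Its coefficient is periodic and nonnegative, and is positive definite away from the other lines. For any solution, $|\xi|^2$ is convex. A bounded solution must therefore be constant, and then zero. So no Floquet multiplier has modulus one. ∎

We will use the identity
$$\tfrac12|\dot q|^2+U-\lambda\langle e,\dot q\rangle+E=\tfrac12|\dot q-X|^2+\mathcal R+\tfrac{d}{ds}v(q). \tag{8}$$

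## 5. The path and the perturbation

Fix a convex $h_*$. Its gradient is a diffeomorphism of $\mathbb R^n$, whose inverse we denote by $c(\omega)$. Let $P\in\mathcal X$ be a trigonometric polynomial in $(\theta,t)$ with coefficients depending on $p$. Such functions are dense, by Fejér summation.

### The path

The harmonics $k$ of $P$ with $\bar k\ne0$ define finitely many hyperplanes $k\cdot(\omega,1)=0$. These cut frequency space into open convex chambers. On each common facet of two chambers, choose a rational *crossing point* lying on only one hyperplane. Assume:

**(O)** At each crossing point $\omega$, with hyperplane given by $k$, the vector $\partial^2h_*(c(\omega))\bar k$ has rational direction.

Through each crossing point draw a short segment in that direction, with rational endpoints in the two chambers. Prescribe also finitely many rational target points inside the chambers. In each chamber, join all endpoints and targets to one further rational point. After subdividing at crossing points and intersections, we obtain a finite connected graph $\Gamma$ with rational vertices.

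Edge interiors lie in chambers, and each crossing point has exactly two edges, in opposite directions. We also allow $\Gamma$ to be a single rational segment inside one chamber. In that case (O) is not needed.

### The models at the vertices

For a frequency $\omega$ and an edge $I$, put
$$\Lambda_\omega=\{k:k\cdot(\omega,1)=0\},\qquad\Lambda_I=\bigcap_{\omega\in I}\Lambda_\omega .$$
The vectors $(\omega,1)$ with $\omega\in I$ span a plane that projects to a two-torus $\mathbb T_I\subset M$. Its annihilator is $\Lambda_I$. The *$\Lambda$-part* of a function is the sum of its harmonics in $\Lambda$.

At a vertex $\omega$, the map $(\theta,t)\mapsto q=\theta-\omega t$ identifies functions having harmonics in $\Lambda_\omega$ with functions on
$$N=\mathbb R^n/(\mathbb Z^n+\mathbb Z\omega).$$
Use the scalar product $\langle\xi,\xi'\rangle=\xi\cdot A^{-1}\xi'$, where $A=\partial^2h_*(c(\omega))$. Let $\mathcal E$ consist of the outgoing directions. If $e$ is the direction of $I$, the preimage of $\ell_e$ in $M$ is $\mathbb T_I$.

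Let $U_0$ be the $\Lambda_\omega$-part of $-P$ at $p=c(\omega)$, minus its minimum. It is zero unless $\omega$ is a crossing point. At a crossing point it depends only on $\bar k\cdot q=\langle A\bar k,q\rangle$, and the edges are parallel to $A\bar k$. So §4 applies at every vertex.

**Lemma 5.** *There is $f_*\in\mathcal X$, arbitrarily close to $P$ and a trigonometric polynomial in $(\theta,t)$, with the following properties at $p=c(\omega)$.*

- **(D1)** *If $\omega$ is a vertex, the $\Lambda_\omega$-part of $-f_*$ is, up to a constant, a potential (7) satisfying Lemma 4.*
- **(D2)** *If $\omega$ belongs to a closed edge $I$, the $\Lambda_I$-part of $-f_*$ has a unique global minimum on $M/\mathbb T_I$, and it is nondegenerate.*
- **(D3)** *If $\omega$ is interior to $I$, all coefficients of $f_*$ in $\Lambda_\omega\setminus\Lambda_I$ vanish.*

*Proof.* We take $f_*=P-\mu g_1+\mu^3g_2$, with $g_1,g_2$ independent of $\mu$. At each vertex prescribe $g_1=GD$ and $g_2=G(2-G)$. Only finitely many harmonics occur.

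Extend their coefficients continuously along each edge $I$, keeping the functions real. For $k\in\Lambda_I$, interpolate linearly. For $k\notin\Lambda_I$, at most one interior point of $I$ is resonant with $k$; make the coefficient vanish there.

At an endpoint of $I$, the $\Lambda_I$-part of $g_1$ is the average of $GD$ in direction $e$. This average vanishes only at the origin of $M/\mathbb T_I$, is positive elsewhere, and has positive Hessian at the origin. Convex combinations retain these properties.

Now approximate the coefficients uniformly on $c(\Gamma)$ by polynomials times $e^{-p\cdot p}$, keeping the finitely many prescribed values exactly. Then $g_1,g_2\in\mathcal X^\omega$. Having a unique nondegenerate global minimum is a $C^2$-open property. It therefore holds for the $\Lambda_I$-part of $g_1-\mu^2g_2$, if the approximation is close and $\mu$ is small. Finally, no nonzero harmonic of $P$ is resonant at an interior point of an edge. This gives (D1)–(D3) for all small $\mu$. ∎

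## 6. All classes on the path are thin

**Proposition 6.** *For $h_*,f_*,\Gamma$ as above there is $\eta>0$ with the following property. If*
$$\|h-h_*\|_{C^2}<\eta,\qquad\|f-f_*\|_{C^2}<\eta,\qquad0<\varepsilon<\eta,$$
*then every $c$ with $\nabla h(c)\in\Gamma$ is thin for $h+\varepsilon f$. Moreover, $|p-c|\le C\sqrt\varepsilon$ on $\mathcal A(c)$.*

*Proof.* Suppose thinness fails along sequences $h_j\to h_*$, $f_j\to f_*$, $\varepsilon_j\to0$ and $c_j$. We pass to subsequences freely. We may assume that $\omega_j=\nabla h_j(c_j)$ lies on a fixed edge $I$ and converges to $\omega$. Put $A=\partial^2h_*(c(\omega))$, use the scalar product given by $A^{-1}$, and let $e$ be a unit direction of $I$. There are two cases.

- **Vertex case.** The point $\omega$ is a vertex and $(\omega_j-\omega)/\sqrt{\varepsilon_j}\to\lambda e$, with $e$ outgoing and $0\le\lambda<\infty$. Put $\bar\omega_j=\omega$, and let $U$ be given by (D1).
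- **Edge case.** Either $\omega$ is interior to $I$, or it is a vertex and $|\omega_j-\omega|/\sqrt{\varepsilon_j}\to\infty$. Put $\bar\omega_j=\omega_j$ and $\lambda=0$. Let $U$ be the function in (D2), minus its minimum.

**Step 1: rescaling.** Let $\nabla h_j(\bar c_j)=\bar\omega_j$, and set
$$q=\theta-\bar\omega_jt,\qquad p=\bar c_j+\sqrt{\varepsilon_j}\,J,\qquad s=\sqrt{\varepsilon_j}\,t.$$
The new Hamiltonian is
$$K_j=\frac{h_j(\bar c_j+\sqrt{\varepsilon_j}J)-h_j(\bar c_j)-\sqrt{\varepsilon_j}\,\bar\omega_j\cdot J}{\varepsilon_j}+f_j(q+\bar\omega_jt,\ \bar c_j+\sqrt{\varepsilon_j}J,\ t).$$

A harmonic $k$ has frequency $k\cdot(\bar\omega_j,1)/\sqrt{\varepsilon_j}$ in the time $s$. For the harmonics making up $U$, this is zero. For every other nonzero harmonic present in $f_*$ at $c(\omega)$, it tends to infinity in modulus, by (D3) and the definition of the two cases. Integrate these finitely many fast terms in $s$. Up to a constant, we get
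$$K_j=\tfrac12J\cdot AJ-U(q)+\partial_s\Theta_j(q,s)+o(1).$$
Here $\Theta_j\to0$ uniformly with all its $q$-derivatives. The remainder tends to zero in $C^2$ with respect to $(q,J)$, uniformly for bounded $J$ and all $q,s$.

The substitution $J=J'-\partial_q\Theta_j$ removes the term $\partial_s\Theta_j$. Identify $J$ with the velocity $AJ$. Then, over bounded intervals of $s$ and for bounded $J$, the flows converge in $C^1$ to the flow of $\frac12|\dot q|^2+U$, uniformly in the initial time. Actions of uniformly Lipschitz curves also converge, since
$$\int\partial_s\Theta_j\,ds=[\Theta_j]-\int\partial_q\Theta_j\cdot\dot q\,ds\to0 .$$

**Step 2: compactness.** Take a weak KAM solution for $c_j$ on $M$, divide it by $\sqrt{\varepsilon_j}$, and write it as $u_j(q,s)$, with $u_j(0,0)=0$. It is a solution for $L_j-J_j\cdot\dot q+E_j$. Here $L_j$ is dual to $K_j$, $E_j$ is a constant, and $J_j=(c_j-\bar c_j)/\sqrt{\varepsilon_j}$ satisfies $AJ_j\to\lambda e$. Also,
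$$u_j(q+m,s)=u_j(q,s)=u_j(q-\bar\omega_j,s+\sqrt{\varepsilon_j}),\qquad m\in\mathbb Z^n. \tag{9}$$

The $K_j$ are uniformly convex and have uniformly bounded second derivatives in $(q,J)$. So (F2) holds in the rescaled variables with constants independent of $j$, on any cover. The upper bound in (1), together with periodicity in $q$, bounds $J$ on backward calibrated curves and makes $u_j$ uniformly Lipschitz in $q$. The same argument with $\bar c=c$ proves the last assertion of the proposition.

The functions $L_j-J_j\cdot\dot q$ are uniformly bounded below, and uniformly bounded at $\dot q=0$. Since each $u_j$ is bounded, testing on long constant curves and long calibrated curves shows that $E_j$ is bounded. The same two kinds of curves give a uniform Lipschitz bound in $s$. By (9), the $u_j$ are uniformly bounded.

We may thus assume $E_j\to E_\infty$ and $u_j\to u$ locally uniformly. The limit is bounded and Lipschitz, and is invariant in $q$ under $\mathbb Z^n+\mathbb Z\omega$. Along Lipschitz curves,
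$$\big[u(q(s),s)\big]_{s_1}^{s_2}\le\int_{s_1}^{s_2}\big(\tfrac12|\dot q|^2+U-\lambda\langle e,\dot q\rangle+E_\infty\big)\,ds, \tag{10}$$
with equality along every limit of Aubry orbits.

**Step 3: localization.** In the vertex case let $Z$ be the set of Lemma 4, lifted to $T\mathbb R^n$. In the edge case put $Z=\{U=0,\ \dot q=0\}$. In that case
$$\{U=0\}=q_*+\mathbb Re+\mathbb Z^n+\mathbb Z\omega$$
is a locally finite union of parallel lines.

We claim that the lifted Aubry orbits stay within $o(1)$ of $Z$. The symmetries in (9) preserve $Z$, so it suffices to show that every limit of Aubry orbits lies in $Z$.

*Edge case.* Constant curves in $\{U=0\}$ give $E_\infty\ge0$. Equality in (10) and boundedness of $u$ then give $E_\infty=0$. They also show that a limit orbit has finite total action
$$\mathcal S=\int_{\mathbb R}(\tfrac12|\dot q|^2+U)\,ds.$$
Choose $s_\pm\to\pm\infty$ with $U(q(s_\pm))\to0$. Modulo the periods of $u$, both points are within $o(1)$ of a fixed bounded segment of $q_*+\mathbb Re$, because $e$ has rational direction. Moving along that segment at constant speed during $[s_-,s_+]$ costs $o(1)$. Hence (10) gives
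$$\mathcal S=\lim\big(u(q(s_+),s_+)-u(q(s_-),s_-)\big)\le0 .$$
So the orbit lies in $Z$.

*Vertex case.* Since $\bar\omega_j=\omega$ is rational, (9) shows that $u$ is independent of $s$ and is a function on $N$. Put $\Psi=u-v$. Use (8) and (10), first on an orbit of $Z$ and then on a limit orbit. Boundedness of $\Psi$ gives $E_\infty=E$.

Let $\mathcal K\subset TN$ be a Hausdorff limit of the images of the Aubry sets. It is compact and invariant, and along its orbits
$$\dot\Psi=\tfrac12|\dot q-X|^2+\mathcal R\ge0.$$
Thus all limit sets in $\mathcal K$ lie in $Z$, and $\Psi$ takes at most two values on $\mathcal K\cap Z$.

Suppose an orbit of $\mathcal K$ is not in $Z$. Then $\Psi$ crosses along it some level $l$ different from those values. Every point of $\mathcal K\cap\{\Psi\ge l\}$ eventually has $\Psi>l$. By compactness and monotonicity, there are $S,\eta'>0$ such that the time-$S$ map sends this set into $\{\Psi\ge l+2\eta'\}$.

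For large $j$, the time-$S$ map on the $j$-th Aubry set therefore sends $\{\Psi\ge l\}$ into $\{\Psi\ge l+\eta'\}$. Moreover, some Aubry orbit enters this trapping region from outside. This contradicts chain recurrence, and proves the claim.

**Step 4: a one-dimensional estimate.** There are $r,C,a>0$ with the following property for large $j$. Consider two lifted orbits calibrated on $\mathbb R$ by the same solution on some cover. Suppose they stay within $r$ of the same component of $Z$ for $|s-s_0|\le T$. Then their difference satisfies
$$|\Delta q(s_0)|\le C\,|\langle e,\Delta q(s_0)\rangle|+Ce^{-aT}. \tag{11}$$
If the component is an equilibrium, the first term can be omitted.

Consider first a component lying over a line. The limit linearization has a tangential part of at most linear growth and a hyperbolic normal part. This is Lemma 4 in the vertex case and follows from (D2) in the edge case. Extend the splitting to a neighbourhood as a function of $\langle e,q\rangle$, and write the phase space difference as $\zeta=\zeta^{\rm tan}+\zeta^{\rm s}+\zeta^{\rm u}$.

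By (F2), $|\zeta|\le C_1|\Delta q|$, with $C_1\ge1$ independent of $j$. Put $\vartheta=1/(4C_1)$, and consider the cones
$$|\zeta^{\rm u}|\ge\vartheta|\zeta|,\qquad|\zeta^{\rm s}|\ge\vartheta|\zeta|.$$
If $\zeta(s_0)$ lies in neither cone, then $|\zeta|\le C_1(|\langle e,\Delta q\rangle|+2\vartheta|\zeta|)$, which gives (11).

For a large fixed $S$, the limit linearization over time $S$ maps the first cone strictly into itself and expands its vectors by at least $3$. The same holds for the second cone in backward time. The normal part of $\zeta$ is $O(r)$, so $|\zeta|=O(r/\vartheta)$ whenever $\zeta$ lies in either cone.

Take $r$ small and $j$ large. By the $C^1$ convergence in Step 1, a difference in the first cone stays in it and at least doubles at each step of length $S$, as long as both orbits remain in the neighbourhood. Since it remains $O(r/\vartheta)$, its initial size is $O(2^{-T/S})$. The second cone is treated in backward time. At an equilibrium there is no tangential part, and every vector lies in one of the two cones. This proves (11).

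**Step 5: thinness.** By Step 3, the Aubry set over $M$ has at most two parts. One lies near a translate of $\mathbb T_I$. The other, possible only in the vertex case, lies near the closed curve $q=O$.

*Proof of (T1).* Choose $0\ne\kappa\in\Lambda_I$; necessarily $\bar\kappa\ne0$. In the vertex case choose it so that its value at $O$ is nonzero in $\mathbb T$. This is possible because $O\notin\ell_e$, and that value is rational.

On each part, $\kappa\cdot z$ converges uniformly to a constant. If there are two parts, the constants are distinct and differ by a rational number. So for some multiple $k=m\kappa$, the function $k\cdot z$ converges to a single constant modulo $1$ on the whole Aubry set. Choose a rational $b$ sufficiently close to that constant. Then $Q<\rho(k)$ on the Aubry set for large $j$.

On a cover (2) associated with $\kappa$, each nonempty part lifts to $\nu\ge2$ disjoint copies. These are the pieces, and each projects injectively. On different pieces, $k\cdot z-b\in\mathbb R/m\nu\mathbb Z$ is close to different integers. So the pieces are separated by $\{Q=1\}$.

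*Proof of (T2).* Use (11) with $T=\infty$. Near each lift of $O$ there is at most one Aubry orbit, so that part is a single periodic orbit.

The other part projects injectively to the two-torus, along $e^\perp$ at fixed $t$. Its orbits become disjoint graphs over $t$. The return map to one circle of the section $\{t=0\}$ therefore preserves order and extends to a circle homeomorphism. By Poincaré's classification, either there is a unique minimal set, or all minimal sets are periodic with the same rotation number. In the latter case they have the same rotation vector, since the normal displacement is bounded.

*Proof of (T3).* Fix a large $j$ and a Mañé orbit $\gamma$ over $\widetilde M$. Both ends of $\gamma$ approach the Aubry set. So for some $l_0$ and all integers $l$, the translate $\gamma(l+\cdot)$ stays within $r$ of $Z$ for $|t|\le|l|-l_0$. All these translates and all Aubry orbits are calibrated by one solution.

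Discard $O(\log(1/d))$ points $\gamma(l)$, and lift the remaining points of $(\mathcal A\cup\gamma)\cap\{t=0\}$ to a bounded fundamental domain. They lie near finitely many components of $Z$. By (11), two points near the same component satisfy
$$|\Delta\theta|\le C|\langle e,\Delta\theta\rangle|+d/2.$$
So $O(1/d)$ sets of diameter at most $d$ suffice.

Thus $c_j$ is thin for large $j$, a contradiction. ∎

## 7. Proof of Theorem 1

Fix $B_1,\dots,B_m$. Given $h_*$ and $P$ satisfying (O), choose rational target frequencies $\omega_i\in\nabla h_*(B_i)$ inside the chambers. Construct $\Gamma$, $f_*$ and $\eta$ as above. Decrease $\eta$ so that, under the hypotheses of Proposition 6, the Aubry set of $(\nabla h)^{-1}(\omega_i)$ has its momenta in $B_i$. Call $(h_*,f_*,\eta)$ a *design*.

Let $h,f,\varepsilon$ satisfy those hypotheses. Theorem 2, applied to $h+\varepsilon f$, provides arbitrarily small analytic potentials $V$ for which every thin class of
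$$h+\varepsilon(f+V/\varepsilon)$$
is interior to its forcing class. For small $V$, Proposition 6 applies to this Hamiltonian, so every class in $(\nabla h)^{-1}(\Gamma)$ is thin. This set is connected, and therefore lies in a single forcing class. By (F3), some orbit visits $B_1,\dots,B_m$ in order.

The existence of such an orbit is an open property. It therefore holds on an open dense subset of
$$\mathcal V_\varepsilon(h)=\bigcup\{f\in\mathcal X:\|f-f_*\|_{C^2}<\eta\},$$
where the union runs over the designs with $\varepsilon<\eta$ and $\|h-h_*\|_{C^2}<\eta$. These open sets increase as $\varepsilon\downarrow0$. It remains to show that their union $\mathcal V(h)$ is dense.

**(a)** If $\partial^2h$ is a constant rational matrix, then (O) holds for $h_*=h$ and every $P$. Lemma 5 gives density.

**(b)** Fix a nonempty open set $\mathcal O\subset\mathcal X$. The set of $\psi$ for which $\mathcal V(h+\psi)$ meets $\mathcal O$ is open, by definition.

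It is also dense among small $\psi$. Choose $P\in\mathcal O$ and its crossing points. Add to $\psi$ an arbitrarily small polynomial times $e^{-p\cdot p}$ whose gradient vanishes at the finitely many corresponding actions, and which makes the total Hessian rational there. Then (O) holds, and Lemma 5 gives $f_*\in\mathcal O$.

Now intersect over a countable basis of sets $\mathcal O$ and over all finite sequences of rational balls $B_i$.

**(c)** For any $h$ and $P$, some chamber is unbounded. Let $\Gamma$ be a rational segment in it whose endpoints correspond to actions more than $R+1$ apart. No crossing occurs, so (O) is not needed. The argument above, with small balls around these two actions, gives (c). ∎
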